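\documentclass[12pt]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{THEOREM}
\newtheorem{cor}{COROLLARY}
\newtheorem{lem}{LEMMA}
\newtheorem{prop}{PROPOSITION}
\theoremstyle{definition}
\newtheorem{rem}{REMARK}
\newtheorem{defn}{DEFINITION}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Ex}{{\mathbb E}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\Co}{{\mathcal C}}
\newcommand{\en}{{\mathfrak e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ht}{\widetilde H}
\newcommand{\Egc}{E^{\rm gc}}
\DeclareMathOperator*{\avg}{Av}

\begin{document}

\title{\bf Absence of Bose-Einstein Condensation in the Ground State
of the Rotating Two-Dimensional Bose Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
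We study the many-body ground state of a trapped two-dimensional Bose
gas in the thermodynamic limit at fixed angular velocity. We prove
that for every non-zero angular velocity, and for a generic trap,
there is no Bose-Einstein condensation, however weak the repulsion
between the particles. More precisely, after a smooth random change of
the trap that vanishes in the limit, the condensate fraction tends to
zero, and in all but a small part of the cloud the phase coherence
decays like a power of the particle number. For generic traps this
confirms a prediction of Sinova, Hanna and MacDonald and of Baym. No
assumption is made on the compressibility, the excitation spectrum or
the presence of a vortex lattice.
\end{abstract}

\section{Introduction}

This paper is concerned with the ground state of $N$ interacting
bosons in a rotating two-dimensional trap. Such a gas is usually
described by Gross-Pitaevskii (GP) theory, in which all particles
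occupy one wave function. In this theory rotation creates vortices and
breaks the rotational symmetry \cite{S02}; see \cite{DS26} for recent
results on the vortex lattice. GP theory has been derived from the
many-body problem in limits where the number of particles per vortex
tends to infinity \cite{LS06,LSY09}, while strongly correlated states
appear for very rapid rotation at fixed $N$ \cite{LeS09}. These
results leave open whether there is a condensate in the thermodynamic
limit, where the interaction, the density and the angular velocity are
fixed.

Without rotation one expects condensation in two dimensions at zero
temperature, and for hard-core lattice bosons at half filling this is
a theorem \cite{KLS88}. Sinova, Hanna and MacDonald \cite{SHM02} and
Baym \cite{B04} predicted that rotation changes the answer. Treating
the oscillations of a vortex lattice in the harmonic approximation,
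they found that the zero-point motion makes the phase correlations
decay algebraically. We know of no proof. The theorems of Hohenberg,
Mermin and Wagner \cite{H67,MW66} and the power-law bounds of McBryan
and Spencer \cite{MS77} need a positive temperature. There are ground
state versions, due to Pitaevskii and Stringari in one dimension
\cite{PS91} and, closest to our problem, to Kapustin and Spodyneiko for
two-dimensional systems with a conserved dipole moment \cite{KS22}.
They {\em assume} that the static density response is bounded at long
wavelengths. Some input of this kind is needed, since the ideal gas
condenses at any angular velocity.

The setting is as follows. Let $\Omega>0$, $x^\perp=(-x^2,x^1)$ for
$x=(x^1,x^2)\in\R^2$, and $D=-i\nabla-\frac\Omega2x^\perp$. In the
rotating frame the one-particle Hamiltonian is
$-\Delta+i\Omega\partial_\varphi+V_{\rm trap}=D^2+W$, with
$W=V_{\rm trap}-\Omega^2|x|^2/4$. On symmetric functions in
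$L^2(\R^{2N})$ we define
\begin{equation}
H_N[W]=\sum_{j=1}^N\big(D_j^2+W(x_j)\big)+\sum_{i<j}v(x_i-x_j)
\end{equation}
as a quadratic form, on the functions for which all terms are finite.
Its ground state energy is $E_N[W]$. The thermodynamic limit is
\begin{equation}\label{limit}
W(x)=V(x/L),\qquad L=\sqrt N\to\infty,
\end{equation}
with $v$ and $\Omega$ fixed. We call $V$ {\em admissible} if
$V\in C^2(\R^2)$, $V(y)\to\infty$ as $|y|\to\infty$, and
$\nabla V\ne0$ almost everywhere.

The interaction $v$ is radial, bounded below, $C^2$ away from the
origin, and zero for $|x|\ge1$. We assume that
\begin{equation}\label{reg}
|x||\nabla v(x)|+|x|^2|\nabla^2v(x)|\le C(1+|v(x)|),
\end{equation}
and that $v$ is superstable \cite{R70}: for some $a,b>0$ and all
finite configurations,
\begin{equation}\label{ss}
\sum_{i<j}v(x_i-x_j)\ge\sum_p\big(aN_p^2-bN_p\big).
\end{equation}
Here $N_A$ is the number of particles in a set $A$, and $p$ runs over
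the unit squares $z+[0,1)^2$, $z\in\Z^2$. Every radial $C^2$ function
$v\ge0$ of this range with $v(0)>0$ qualifies, and so do inverse powers
with a smooth cutoff.

For a normalized $\Psi$ let $\gamma_\Psi$ be the one-particle density
matrix, with trace $N$. The {\em condensate fraction} $n_0(N,V)$ is the
maximum of $\|\gamma_\Psi\|/N$ over the ground states of
$H_N[V(\cdot/L)]$. Bose-Einstein condensation means that
$\liminf_Nn_0(N,V)>0$.

We shall perturb the trap slightly. Fix
$\theta_0\in C_c^\infty((-1,1)^2)$ with $0\le\theta_0\le1$ and
$\theta_0=1$ on $[-\frac34,\frac34]^2$. For a square $Q$ with center
$z_Q$ and side $\ell$, let $\theta_Q(x)=\theta_0((x-z_Q)/\ell)$, and
let $tQ$ be the concentric square of side $t\ell$. Put
$\alpha=10^{-3}$ and $\eps=L^{-1/10}$. Let $\D$ be the set of half-open
dyadic squares in the disc $|x|\le L^{1+\alpha}$ with sides in
$[L^{1-2\alpha},L^{1-\alpha}]$, and let
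\begin{equation}\label{pert}
U=\eps\sum_{Q\in\D}\xi_Q\theta_Q,\qquad u_N(y)=U(Ly),
\end{equation}
with independent $\xi_Q$, uniformly distributed in $[-1,1]$. For every
realization
\begin{equation}\label{small}
\|\nabla^ku_N\|_\infty\le C_kL^{2k\alpha-1/10}\ln L ,
\end{equation}
so $u_N$ tends to zero together with, say, its first ten derivatives.

Our main result is that for every $\Omega>0$ and every admissible $V$
\begin{equation}\label{main}
\lim_{N\to\infty}\Ex\,n_0(N,V+u_N)=0 .
\end{equation}
In fact, with high probability, once a region containing a small
fraction of the particles is discarded, no one-particle state is
occupied by more than $N^{1-\eta}$ particles, for some $\eta>0$. It
follows from (\ref{main}) that the $N$-independent traps with
condensation form a set that is both meager and of Gaussian measure
zero. We do not prove that this set is empty. In particular, the
exactly harmonic trap with $U=0$ remains undecided. Hard cores are not
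covered either.

The plan is the following. Section \ref{sloc} contains local bounds on
the energy. In Section \ref{sresp} we prove the bound on the density
response that had to be assumed in earlier work. This is the only place
where the randomness is used; the idea of combining a vanishing random
perturbation with concavity comes from spin glass theory \cite{GG98}.
In Section \ref{sdef} we show that the phase can be turned in a region
of size $\ell$ at an energy cost of order $\ell^{-2}$, if the particles
are moved along a suitable area-preserving flow. The underlying
symmetry is well known in physics \cite{GMP86,WM13,DMNS22}. Section
\ref{sdecay} combines these facts in an induction over length scales,
which yields algebraic decay. Absence of condensation is deduced in
Section \ref{sbec}, and Section \ref{sharm} gives an explicit rate in
(\ref{main}) for $V(y)=|y|^2$.

\section{Local energy bounds}\label{sloc}

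We fix an admissible $V$ and a compact set $\Lambda\subset\R^2$ on
which $\nabla V\neq0$. Constants $C,c>0$ depend only on $v$, $\Omega$,
$V$, $\Lambda$ and $\theta_0$, and $N$ is assumed large, depending only
on these data.

Let $\bar v=|v|+1_{\{|x|\le2\}}$ and write $v_{ij}=v(x_i-x_j)$. The
energy in a set $A$ is measured by the positive form
\begin{equation}
\K(A)=\sum_j\Big(D_j\cdot1_A(x_j)D_j
+1_A(x_j)\Big(1+\sum_{i\ne j}\bar v_{ij}\Big)\Big).
\end{equation}
We have $\bar v\le v+C1_{\{|x|\le2\}}$, and the number of pairs within
distance $2$ is at most $C\sum_pN_p^2$. So (\ref{ss}) implies, for some
$\delta_0>0$,
\begin{equation}\label{ss2}
\sum_{i<j}(v_{ij}-2\delta_0\bar v_{ij})
\ge\sum_p\Big(\frac a2N_p^2-bN_p\Big).
\end{equation}

We use localization in Fock space (see \cite{L11}). Let $0\le\chi\le1$
be Lipschitz. Apply the isometry
$f\mapsto\chi f\oplus\sqrt{1-\chi^2}f$ to each particle of a state
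$\Psi$, and trace out the particles in the second summand. The result
is a mixed state with variable particle number, whose energy is
\begin{equation}\label{loc}
\sum_j\|D_j\chi(x_j)\Psi\|^2+\Big\langle\sum_j\chi(x_j)^2W(x_j)
+\sum_{i<j}\chi(x_i)^2\chi(x_j)^2v_{ij}\Big\rangle_\Psi .
\end{equation}
It is therefore at least $\Egc[W]=\inf_{n\ge0}E_n[W]$.

\begin{lem}[Local energy]\label{lloc}
Let $W\ge-C$ be continuous and tend to infinity. For every square $Q$
of side at least one,
\begin{equation}
\K(Q)\le C\big(|Q|+H_N[W]-\Egc[W]\big).
\end{equation}
\end{lem}

\begin{proof}
Let $w(x)=\kappa\exp(-\kappa\,{\rm dist}(x,Q))$ with a small constant
$\kappa$, and $w_j=w(x_j)$. We take $\chi^2=1-w$ in (\ref{loc}). Since
$|\nabla\chi|^2+|\nabla\sqrt w|^2\le Cw$, the IMS formula gives
\[
H_N[W]-\Egc[W]\ge\frac12\sum_jD_j\cdot w_jD_j
+\sum_{i<j}(w_i+w_j-w_iw_j)v_{ij}-C\sum_jw_j .
\]
Put $m_{ij}=\min\{w_i,w_j\}$. If $|x_i-x_j|\le2$, then
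$w_i+w_j-w_iw_j=2m_{ij}(1+O(\kappa))$. For small $\kappa$ the second
sum is thus at least $2\sum m_{ij}(v_{ij}-\delta_0\bar v_{ij})$. Apply
(\ref{ss2}) to the particles with $w_j>t$ and integrate over $t>0$.
This shows that the second sum is at least
\[
2\delta_0\sum_{i<j}m_{ij}\bar v_{ij}
+a\sum_p(\inf_pw)N_p^2-2b\sum_jw_j .
\]
For any constant $C$ we have
$C\sum_jw_j\le a\sum_p(\inf_pw)N_p^2+C'\int w$. Since
$\int w\le C|Q|$, and $w\ge c$ within distance $2$ of $Q$, the lemma
follows.
\end{proof}

Next we compare the gas with homogeneous gases in squares of side
$s=\sqrt L$. Let $E^{\rm D}(n)$ be the Dirichlet ground state energy of
$n$ particles in such a square, with $W=0$. By magnetic translation
invariance it does not depend on the position of the square. Define
\begin{equation}\label{defe}
\en(w)=s^{-2}\min_{n\ge0}\big(E^{\rm D}(n)+nw\big),\qquad w\in\R .
\end{equation}
This function is concave and non-decreasing. By (\ref{ss}),
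$E^{\rm D}(n)\ge cn^2/s^2-bn$. Hence $\en(w)=0$ for $w\ge b$, and every
minimizing $n$ is at most $C[b-w]_+s^2$. In particular, $\en$ and
$\en'$ are bounded on bounded sets, uniformly in $L$. Placing single
particles in well separated unit squares shows that $\en(w)\le-c|w|$
for $w\le-C$. For such $w$ every minimizing $n$ is at least $cs^2$,
because $s^2\en(w)\ge n(w-b)$.

\begin{lem}[Local density approximation]\label{llda}
Let $W=V(\cdot/L)+W_1$ with $|W_1|\le1$ and $|\nabla W_1|\le1/L$.
Uniformly for $\mu$ in a bounded set,
\begin{equation}\label{lower}
E_N[W]-\mu N\ge\Egc[W-\mu]\ge\int\en(W-\mu)-CL^{3/2}.
\end{equation}
Moreover, there is a $\mu$, depending on $W$, with $|\mu|\le C$ and
\begin{equation}\label{upper}
E_N[W]-\mu N\le\int\en(W-\mu)+CL^{3/2}.
\end{equation}
\end{lem}

\begin{proof}
The first inequality in (\ref{lower}) is trivial. For the second it
suffices to consider states with $\langle H_n[W-\mu]\rangle\le0$. They
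satisfy $\langle\K(\R^2)\rangle\le CL^2$ by (\ref{ss2}), since
$W-\mu\ge b+1$ outside $O(L^2)$ unit squares. We use a sliding
localization, as in \cite{CLY88}. Let $\chi(x)$ be the minimum of $1$
and the distance from $x$ to the complement of $[-s/2,s/2]^2$. For
$\chi(\cdot-z)$ the energy (\ref{loc}), with $W-\mu$ in place of $W$,
is at least $s^2\en(W_z-\mu)$, where $W_z$ is the minimum of $W$ on the
translated square.

Integrate over $z$ and divide by $\int\chi^2=s^2(1+O(1/s))$. This
reproduces the external potential exactly and the kinetic energy up to
$O(n/s)$, and it multiplies each $v_{ij}$ by $1+O(1/s)$. The total
error is $O(L^2/s)$. Finally, $\en(W_z-\mu)$ and $\en(W(z)-\mu)$ vanish
for $|z|\ge CL$ and differ by $O(s/L)$. This proves (\ref{lower}).

For (\ref{upper}), fill the plane with Dirichlet squares of side $s$,
separated by corridors of width one. Let $W_k$ be the maximum of $W$ on
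the $k$-th square, and put $n_k$ particles into it, where $n_k$ is a
minimizer in (\ref{defe}) for $w=W_k-\mu$. The sum of the $n_k$ is
monotone in $\mu$. It vanishes for $\mu\le-C$ and exceeds $N$ for
$\mu\ge C$. At the value of $\mu$ where it crosses $N$ we switch from
the smallest to the largest minimizer in one square after another. In
this way we achieve $N-Cs^2\le\sum n_k\le N$. The missing particles are
placed in separated unit squares just outside the occupied region, at a
cost $O(s^2)$. The symmetrized product state gives
$E_N[W]-\mu N\le\sum_ks^2\en(W_k-\mu)+Cs^2$. The sum differs from the
integral in (\ref{upper}) by $O(L^2/s+Ls)$.
\end{proof}

From now on $W=V(\cdot/L)+U$, with $U$ as in (\ref{pert}), and $\mu$ is
the number in (\ref{upper}). We write
\[
H=H_N[W],\qquad\Ht=H-E_N[W]\ge0,\qquad P_\omega=1_{[0,\omega]}(\Ht).
\]
The projections $P_\omega$ have finite rank. A normalized $\Psi$ is
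called {\em low-lying} if $\langle\Ht\rangle_\Psi\le1/N$. All ground
states are low-lying.

\begin{cor}[A priori bounds]\label{cap}
For every realization of $U$ and every square $Q$ of side
$\ell\ge L^{3/4}$,
\begin{equation}\label{KQ}
\K(Q)\le C(\ell^2+\Ht).
\end{equation}
There is a constant $R_0$ such that all low-lying states satisfy
\begin{equation}\label{tight}
\sum_p\langle N_p^2\rangle\le CN,\qquad
\langle N_{\{|x|\ge R_0L\}}\rangle\le CN^{3/4}.
\end{equation}
\end{cor}

\begin{proof}
Lemma \ref{llda} gives $E_N[W-\mu]-\Egc[W-\mu]\le CL^{3/2}$, so
(\ref{KQ}) follows from Lemma \ref{lloc} for $W-\mu$. The first bound
in (\ref{tight}) follows from (\ref{ss}) and $E_N[W]\le CN$. For the
second, let $W'=W-\zeta(\cdot/L)$, where $0\le\zeta\le\frac12$,
$|\nabla\zeta|\le\frac12$, and $\zeta(y)=\frac12$ for $|y|\ge R_0$. For
large $R_0$ we can let $\zeta$ vanish on so large a disc that
$\en(W'-\mu)=\en(W-\mu)$ everywhere. Lemma \ref{llda} then gives
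$\langle\sum_j\zeta(x_j/L)\rangle\le E_N[W]+1/N-E_N[W']\le CL^{3/2}$.
\end{proof}

\section{The density response}\label{sresp}

For $Q\in\D$ let $n_Q=\sum_j\theta_Q(x_j)$, and let $c_Q$ be its
expectation in some fixed ground state. The response to the potential
$\pm h\theta_Q$, $h>0$, is measured by
\begin{equation}
R_Q(h)=2E_N[W]-E_N[W+h\theta_Q]-E_N[W-h\theta_Q]\ge0 .
\end{equation}
The variational principle gives
$E_N[W\pm h\theta_Q]\le E_N[W]\pm hc_Q$. Hence
$E_N[W\mp h\theta_Q]\ge E_N[W]\mp hc_Q-R_Q(h)$, which is the operator
inequality
\begin{equation}\label{dom}
\pm h\,(n_Q-c_Q)\le\Ht+R_Q(h).
\end{equation}

For a square of side $\ell$ we shall need $R_Q(h)\lesssim\ell^2h^2$
when $h$ is of order $\ell^{-2}$. This concerns energies far below the
error in Lemma \ref{llda}. On average, however, the response to a weak
potential is bounded by the response to a much stronger one. Let
$\D_\Lambda$ consist of the largest squares of $\D$ that meet
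$L\Lambda$, together with all their subsquares in $\D$.

\begin{prop}[Bound on the response]\label{presp}
For every side length $\ell$ and all $0<h\le\eps$,
\begin{equation}
\sum_{Q\in\D_\Lambda,\ |Q|=\ell^2}\Ex\,R_Q(h)\le CL^2h^2 .
\end{equation}
\end{prop}

\begin{proof}
Fix all random variables except $t=\eps\xi_Q$. The energy is a concave
function of $t\in\R$. If $-\rho$ denotes its second derivative, then
$\rho$ is a positive measure and
$R_Q(h)=\int[h-|t-t'|]_+\,\rho(dt')$. The average of this over
$|t|\le\eps$ is at most $h^2\rho([-2\eps,2\eps])/(2\eps)$. On the other
hand, $R_Q(4\eps)\ge\eps\rho([-2\eps,2\eps])$ for all $|t|\le\eps$.
Therefore
\begin{equation}\label{weakstrong}
\Ex\,R_Q(h)\le\frac{h^2}{2\eps^2}\,\Ex\,R_Q(4\eps).
\end{equation}

Let $d(w)=2\en(w)-\en(w+4\eps)-\en(w-4\eps)\ge0$. We use (\ref{upper})
for $W$, and (\ref{lower}) with the same $\mu$ for $W\pm4\eps\theta_Q$.
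Since $\en$ is concave and $0\le\theta_Q\le1$, we get
\[
R_Q(4\eps)\le\int_{2Q}d(W(x)-\mu)\,dx+CL^{3/2}.
\]
The squares $2Q$ have bounded overlap, and after scaling by $1/L$ they
lie in a small neighborhood of $\Lambda$. By (\ref{small}), this
neighborhood is covered by finitely many fixed rectangles, on each of
which one partial derivative of $V+u_N$ is bounded away from zero. The
image of its Lebesgue measure under $V+u_N-\mu$ thus has a bounded
density, supported in a bounded interval $I$. Since $\en'$ is monotone
and locally bounded, $\int_Id\le C\eps^2$. Hence, for every
realization,
\[
\sum_QR_Q(4\eps)\le CL^2\eps^2+C(L/\ell)^2L^{3/2}\le CL^2\eps^2,
\]
where we used $\eps^2\ell^2\ge L^{3/2}$. Now apply (\ref{weakstrong}).
\end{proof}

\section{Area-preserving deformations}\label{sdef}

The results of this section hold for every realization of $U$. For a
real function $\theta$ and a real vector field $u$, both in
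$C_c^\infty$, let $g=\theta+\frac12(u\cdot D+D\cdot u)$. The components
of $D$ satisfy $[D^1,D^2]=i\Omega$. For a function $f$ we therefore
have
\begin{equation}\label{comm}
\begin{split}
i[g,f]&=u\cdot\nabla f,\\
i[g,D^k]&=-\partial_k\theta-\Omega(u^\perp)^k-(\partial_ku)\cdot D
+\tfrac i2\,\partial_k\,{\rm div}\,u .
\end{split}
\end{equation}
The unitary $e^{itg}$ is composition with the flow $\phi_t$ of $u$,
followed by multiplication by a smooth function that equals one outside
a compact set. By (\ref{reg}), the quantity $1+|v(x-y)|$ changes along
the flow by at most a factor $\exp(C|t|\|\nabla u\|_\infty)$.

Let $G=\sum_jg_j$. It follows that $e^{itG}$ preserves the form domain
of $H$, and that $H_t=e^{itG}He^{-itG}$ is a twice differentiable
family of forms on it. This domain is contained in the domain of $G$.
Between eigenvectors $\Phi',\Phi$ of $H$ we have $H_0'=i[G,H]$. To see
this, divide the identity
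\[
\langle e^{itG}\Phi'|(H_t-H)\Phi\rangle
=\langle H\Phi'|e^{-itG}\Phi\rangle-\langle e^{itG}\Phi'|H\Phi\rangle
\]
by $t$ and let $t\to0$.

For $Q\in\D_\Lambda$ we choose $\theta=\theta_Q$ and
$u=\Omega^{-1}(\nabla\theta_Q)^\perp$. This gives the generator
\begin{equation}
G_Q=n_Q+J_Q,\qquad
J_Q=\Omega^{-1}\sum_j(\nabla\theta_Q)^\perp(x_j)\cdot D_j .
\end{equation}
The one-particle unitary acts as the constant $e^{it}$ on $\frac32Q$
and as the identity outside $2Q$. The point of this choice, which needs
$\Omega\ne0$, is that the first two terms of $i[g,D^k]$ cancel.

\begin{lem}[Cost of a phase twist]\label{ltwist}
Let $Q\in\D_\Lambda$ have side $\ell$. Then
\begin{align}
e^{itG_Q}\Ht e^{-itG_Q}&\le3\Ht+C\ell^{-2}
&&\text{for }|t|\le\pi,\label{cost}\\
\|(1-P_\omega)G_QP_{\ell^{-2}}\|&\le C(\omega\ell^2)^{-1/2}
&&\text{for }\omega\ge2\ell^{-2}.\label{high}
\end{align}
\end{lem}

\begin{proof}
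Since ${\rm div}\,u=0$, (\ref{comm}) reduces to
$i[g,D^k]=-(\partial_ku)\cdot D$. Integrating, we find
$e^{itg}De^{-itg}=A_tD$, where $A_t$ is the inverse transpose of the
Jacobian matrix of $\phi_t$. Thus
\[
\langle H_t\rangle_\Psi=\sum_j\|A_t(x_j)D_j\Psi\|^2
+\Big\langle\sum_jW(\phi_t(x_j))
+\sum_{i<j}v\big(\phi_t(x_i)-\phi_t(x_j)\big)\Big\rangle_\Psi .
\]
By scaling,
$\phi_t(x)=z_Q+\ell\phi^0_{t/\ell^2}((x-z_Q)/\ell)$, where $\phi^0$ is
a fixed smooth flow. For $k=1,2$ and $|t|\le\pi$, the $k$-th
$t$-derivatives of $A_t$, of $W\circ\phi_t$ and of
$(\phi_t(x)-\phi_t(y))/|x-y|$ are therefore $O(\ell^{-2k})$. Points
outside $2Q$ do not move. With (\ref{reg}) and (\ref{KQ}) we obtain
\[
\pm H_t''\le C\ell^{-4}\K(2Q)\le C\ell^{-2}(1+\Ht).
\]
Taylor's formula now gives
\[
0\le H_{\pm t}-E_N[W]\le\Ht\pm tH_0'+C\ell^{-2}(1+\Ht).
\]
Adding the inequalities for the two signs, as in \cite{P81}, yields
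(\ref{cost}). Taking $t=1$ yields $\pm H_0'\le C(\Ht+\ell^{-2})$.

The operator $Y=(1-P_\omega)G_QP_{\ell^{-2}}$ has finite rank, and
$H_0'=i[G_Q,\Ht]$ implies
\[
Y=\Ht^{-1}Y\Ht+i\Ht^{-1}(1-P_\omega)H_0'P_{\ell^{-2}} .
\]
The first term has norm at most $\frac12\|Y\|$. By the form bound on
$H_0'$, the second has norm at most $C\omega^{-1/2}\ell^{-1}$. This
proves (\ref{high}).
\end{proof}

At low energy $n_Q$ is controlled by (\ref{dom}), but the current $J_Q$
is not. We treat it by balancing the Coriolis force against the stress.
Let $M\ge1$ be an integer, and let $B\ge\max\{M,4\}$ be a power of two.
Consider $Q\in\D_\Lambda$ whose side $\ell$ satisfies
\begin{equation}\label{room}
\ell B^{-M}\ge L^{1-2\alpha}.
\end{equation}
This implies $B\le L^\alpha$. For $0\le k\le M$ let $\D_k(Q)$ be the
set of dyadic subsquares of $Q$ with side $\ell_k=\ell B^{-k}$. We
write $\avg$ for the average over a finite set, and $P=P_{L^{-3/2}}$.

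\begin{lem}[The current is small on most scales]\label{lcur}
We have $\|PJ_{Q'}P\|\le C$ for all $Q'\in\D_\Lambda$. For $Q$ as above
and $\Phi=P\Phi$,
\begin{equation}\label{square}
\sum_{k=0}^{M-1}\ \avg_{Q'\in\D_k(Q)}\|PJ_{Q'}\Phi\|^2\le C\|\Phi\|^2,
\end{equation}
with $C$ independent of $M$ and $B$.
\end{lem}

\begin{proof}
For a function $\tau$ with values in the real symmetric $2\times2$
matrices define the stress
\[
S(\tau)=\sum_j\Big(-2D_j\cdot\tau(x_j)D_j
+\frac12\sum_{i\ne j}\nabla v(x_j-x_i)\cdot\tau(x_j)(x_j-x_i)\Big).
\]
If $\tau$ vanishes outside a square $A$ of side at least $L^{3/4}$,
then (\ref{reg}) and (\ref{KQ}) give
\begin{equation}\label{stress}
\|PS(\tau)P\|\le C\|\tau\|_\infty|A| .
\end{equation}

Let $Q'$ have side $\ell'$, and let $F$ be the $N$-particle generator
belonging to $\theta=0$ and $u=\nabla\theta_{Q'}$. By (\ref{comm}),
\[
i[F,H]=-2\Omega^2J_{Q'}+S(\nabla^2\theta_{Q'})+Y',\qquad
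\pm Y'\le C\Big(\frac1{\ell'^3}+\frac1{\ell'L}\Big)\K(3Q').
\]
Here $Y'$ collects the term containing $\nabla\Delta\theta_{Q'}$, the
Taylor remainder of $\nabla\theta_{Q'}(x_j)-\nabla\theta_{Q'}(x_i)$,
and the term $\nabla\theta_{Q'}\cdot\nabla W$. Since
$\pm F\le C\K(2Q')/\ell'$, we have
$\|P[F,H]P\|\le2L^{-3/2}\|PFP\|\le CL^{-1/2}$. Using (\ref{KQ}) for
$Y'$ as well, we get
\begin{equation}\label{balance}
\big\|P\big(2\Omega^2J_{Q'}-S(\nabla^2\theta_{Q'})\big)P\big\|
\le CL^{-\alpha}.
\end{equation}
With (\ref{stress}) this proves the first claim.

Divide $3Q$ into dyadic squares $q$ of side $\ell_M$. Define a
symmetric matrix $\sigma(x)$, whose entries are vectors in the
$N$-particle Hilbert space, by requiring that
\[
\tau:\sigma(x)=|q|^{-1}PS(\tau1_q)\Phi\qquad(x\in q)
\]
for all constant $\tau$. Put $\sigma=0$ outside $3Q$. By
(\ref{stress}), $\|\sigma(x)\|\le C\|\Phi\|$. For $Q'\in\D_k(Q)$ with
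$k<M$, replacing $\nabla^2\theta_{Q'}$ by its averages over the squares
$q$ changes it by $O(\ell_k^{-2}/B)$, and only on $3Q'$. So
(\ref{stress}) and (\ref{balance}) give
\begin{equation}\label{coef}
\|PJ_{Q'}\Phi\|\le C\Big\|\int\nabla^2\theta_{Q'}:\sigma\Big\|
+\frac CB\|\Phi\|.
\end{equation}

Let $\psi_{Q'}$ be a fixed entry of the matrix
$\ell'\nabla^2\theta_{Q'}$. These functions have mean zero. For two
squares with sides $\ell''\le\ell'$, their inner product is therefore
$O((\ell''/\ell')^2)$, and it vanishes unless the doubled squares meet.
The Schur test, with the side lengths as weights, shows that the Gram
matrix is bounded. The $\psi_{Q'}$ thus satisfy Bessel's inequality up
to a constant, also for vector-valued functions. Hence
\[
\sum_{k<M}\sum_{Q'\in\D_k(Q)}\ell_k^2
\Big\|\int\nabla^2\theta_{Q'}:\sigma\Big\|^2
\le C\int\|\sigma\|^2\le C\ell^2\|\Phi\|^2 .
\]
Dividing by $\ell^2$ and using (\ref{coef}) and $M\le B$, we obtain
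(\ref{square}).
\end{proof}

\section{Decay of phase coherence}\label{sdecay}

For $z\in\Z^2$ let
\[
X_z=\{|x-z|<L^{1-3\alpha}\},\qquad Y_z=\{|x-z|>3L^{1-\alpha}\}.
\]
Fock space is the tensor product of the Fock spaces over $X_z\cup Y_z$
and over the annulus between these two sets.

\begin{defn}[Phase coherence]
For an integer $\nu\ge1$ let $\Co_\nu(z;\Phi',\Phi)$ be the supremum of
$|\langle\Phi'|O\Phi\rangle|$ over all operators $O$ with $\|O\|\le1$
that act on the first factor only and move $\nu$ particles from $Y_z$
to $X_z$, i.e.,
\[
[N_{X_z},O]=\nu O,\qquad[N_{Y_z},O]=-\nu O.
\]
We write $\Co_\nu(z;\Psi)=\Co_\nu(z;\Psi,\Psi)$.
\end{defn}

This quantity contains more information than $\gamma_\Psi$. The
eigenvalues of $\gamma_\Psi$ can be small merely because $\Psi$ is a
superposition of rotated or translated copies of a condensate with many
vortices. The operator $O$, however, may include any measurement of the
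vortex positions in $X_z$ and $Y_z$.

If $z\in Q\in\D_\Lambda$, then $X_z\subset\frac32Q$ and $Y_z$ is
disjoint from $2Q$. Every $O$ as in the definition therefore satisfies
\begin{equation}\label{turn}
e^{-itG_Q}Oe^{itG_Q}=e^{-i\nu t}O .
\end{equation}
We shall construct twists that reverse the sign of $O$ but hardly
change a state of low energy.

Let $\Gamma\ge1$ be a parameter and put
\begin{equation}\label{MB}
M=\lceil C_1\Gamma^2\rceil,\qquad B=2^{8M},
\end{equation}
with a large constant $C_1$. A square $Q'\in\D_\Lambda$ of side $\ell'$
is called {\em regular} if
\begin{equation}\label{regular}
R_{Q'}(h)\le\Gamma\ell'^2h^2\qquad
\text{for }h=\ell'^{-2}\text{ and for }h=B^{-1/2}\ell'^{-2}.
\end{equation}
Let $Q$ satisfy (\ref{room}). A square $q\in\D_M(Q)$ has one ancestor
$Q_k\in\D_k(Q)$ for each $0\le k<M$. We call $q$ {\em good} if at least
half of these ancestors are regular. On the form domain of $H$ we use
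the norms
\begin{equation}
\|\Phi\|_\ell^2=\|\Phi\|^2+B^{3/2}\ell^2\langle\Phi|\Ht\Phi\rangle,
\end{equation}
which increase with $\ell$.

\begin{prop}[Almost invisible twists]\label{ptwist}
Let $C_1$ be large enough, let $\nu\ge1$, and let $Q\in\D_\Lambda$
satisfy (\ref{room}). For each good $q\in\D_M(Q)$ there is a unitary
$T_q$ such that $T_q^*OT_q=-O$ for all $z\in q\cap\Z^2$ and all $O$ in
the definition of $\Co_\nu(z;\cdot)$. For every $\Phi$ in the form
domain,
\begin{equation}\label{contract}
\|T_q\Phi\|_{\ell_M}\le2\|\Phi\|_\ell,\qquad
\avg_{q\in\D_M(Q)}1_{\{q\ {\rm good}\}}\|(1-T_q)\Phi\|_{\ell_M}
\le\frac1{32}\|\Phi\|_\ell .
\end{equation}
\end{prop}

\begin{proof}
Let $I$ be the set of those $k<M$ for which the ancestor $Q_k$ of $q$
is regular. Define
\[
Z_k=G_{Q_k}-c_{Q_k},\qquad\bar Z_q=\frac1{|I|}\sum_{k\in I}Z_k,\qquad
T_q=\exp(i\pi\bar Z_q/\nu).
\]
Since $2Q_{k+1}\subset\frac32Q_k$, the groups generated by the $Z_k$
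commute. So $T_q$ is a product of at most $M$ twists, and (\ref{turn})
gives $T_q^*OT_q=-O$.

Let $\|\Phi\|_\ell=1$. Repeated use of (\ref{cost}) shows that
$T_q^*\Ht T_q\le3^M(\Ht+C\ell_{M-1}^{-2})$. Since
$\ell_M=\ell_{M-1}/B$, it follows that
\begin{equation}\label{energy}
B^{3/2}\ell_M^2\big(\langle\Phi|\Ht\Phi\rangle
+\langle T_q\Phi|\Ht T_q\Phi\rangle\big)\le C3^MB^{-1/2}.
\end{equation}
The right side is small by (\ref{MB}). This gives the first bound in
(\ref{contract}).

Let $\Phi_0=P_{\ell^{-2}/B}\Phi$, so that
$\|\Phi-\Phi_0\|\le B^{-1/4}$. Put $\omega_k=\ell_k^{-2}$ and note that
$2\omega_k\le L^{-3/2}$. For $k\in I$, (\ref{dom}) and (\ref{regular})
give
\begin{align*}
\|P_{2\omega_k}(n_{Q_k}-c_{Q_k})P_{2\omega_k}\|&\le2+\Gamma,\\
\|P_{\omega_k/B}(n_{Q_k}-c_{Q_k})P_{\omega_k/B}\|
&\le(1+\Gamma)B^{-1/2}.
\end{align*}
Combining these bounds with (\ref{high}) and $\|PJ_{Q_k}P\|\le C$, we
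obtain
\begin{align*}
\|Z_k\Phi_0\|&\le C\Gamma,\\
\|(1-P_{B\omega_k})Z_k\Phi_0\|&\le CB^{-1/2},\\
\|P_{\omega_k/B}Z_k\Phi_0\|&\le2\Gamma B^{-1/2}+\|PJ_{Q_k}\Phi_0\| .
\end{align*}
Up to the last two errors, $Z_k\Phi_0$ lies in the spectral subspace of
$\Ht$ for the interval $(\omega_k/B,B\omega_k]$. These intervals are
disjoint, because $\omega_{k+1}=B^2\omega_k$. By orthogonality and
$|I|\ge M/2$,
\[
\|\bar Z_q\Phi_0\|\le C\Gamma\big(M^{-1/2}+B^{-1/2}\big)
+\frac2M\sum_{k<M}\|PJ_{Q_k}\Phi_0\| .
\]
By (\ref{square}) and the Cauchy-Schwarz inequality, the average of the
last term over $q$ is at most $CM^{-1/2}$. Finally,
$\|(1-T_q)\Phi\|\le\pi\|\bar Z_q\Phi_0\|+2B^{-1/4}$. Together with
(\ref{energy}) this bounds the average in (\ref{contract}) by
$C\Gamma M^{-1/2}+C3^{M/2}B^{-1/4}$, which is less than $1/32$ for
large $C_1$.
\end{proof}

Since Proposition \ref{ptwist} holds for all $\Phi$, and not only for
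ground states, it can be iterated. In the next theorem the supremum is
over all low-lying states of $H$. The proof bounds it by a measurable
function of the $\xi_Q$, so $\Ex$ may be read as an outer expectation.

\begin{thm}[Algebraic decay of phase coherence]\label{tdecay}
Let $\Omega>0$, let $V$ be admissible, and let $\Lambda$ be a compact
set on which $\nabla V\ne0$. There are constants $C$ and $N_0$ such
that for all $N\ge N_0$, $0<\eta\le1$ and $\nu\ge1$
\begin{equation}\label{decay}
\Ex\,\sup_\Psi\frac1N\,\#\big\{z\in\Z^2\cap L\Lambda:\
\Co_\nu(z;\Psi)>N^{-\eta}\big\}\le C\big(\eta^{1/4}+N^{-\eta}\big).
\end{equation}
\end{thm}

\begin{proof}
Choose $\Gamma^4=\alpha/(128C_1^2\eta)$. We may assume $\Gamma\ge1$,
since otherwise (\ref{decay}) is trivial. Let $\lambda_0$ be the
largest side length in $\D$ and $\lambda_j=\lambda_0B^{-Mj}$. Let $m$
be the largest integer with $\lambda_m\ge L^{1-2\alpha}$. By
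(\ref{MB}), $m+2\ge\alpha\log_2N/(16M^2)$ and $M\le2C_1\Gamma^2$.
Hence
\begin{equation}\label{m}
2^{-m}\le4N^{-2\eta}.
\end{equation}
If $m=0$, (\ref{decay}) is again trivial. So let $m\ge1$, which implies
$B\le L^\alpha$.

The squares in $\D_\Lambda$ of side $\lambda_j$ form {\em generation}
$j$. Let $k_j(z)$ be the number of good squares containing $z$ in the
generations $j+1,\dots,m$. We claim that for $Q$ of generation $j$ and
all $\Phi',\Phi$ in the form domain
\begin{equation}\label{ind}
\avg_{z\in Q\cap\Z^2}16^{k_j(z)}\,\Co_\nu(z;\Phi',\Phi)
\le2^{m-j}\|\Phi'\|_{\lambda_j}\|\Phi\|_{\lambda_j}.
\end{equation}
This is clear for $j=m$. Assume it for $j+1$, and let both norms on the
right be one. The squares $q\in\D_M(Q)$ that are not good contribute at
most $2^{m-j-1}$ to the left side. If $q$ is good and $z\in q$, then
$T_q^*OT_q=-O$ gives
\[
2\langle\Phi'|O\Phi\rangle=\langle(1-T_q)\Phi'|O\Phi\rangle
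+\langle T_q\Phi'|O(1-T_q)\Phi\rangle .
\]
The vectors on the right depend on $q$, but not on $z$ or $O$. We can
therefore apply the induction hypothesis in $q$ to both terms, and then
average over $q$ by means of (\ref{contract}). The good squares
contribute at most
\[
16\cdot2^{m-j-1}\cdot\frac12\Big(\frac1{32}+\frac2{32}\Big)<2^{m-j-1}.
\]
This proves (\ref{ind}).

A low-lying $\Psi$ satisfies
$\|\Psi\|_{\lambda_0}^2\le1+B^{3/2}L^{-2\alpha}\le2$. We sum
(\ref{ind}) over generation $0$ and get
\[
\sum_{z:\ k_0(z)\ge m/2}\Co_\nu(z;\Psi)\le CN2^{-m}.
\]
By (\ref{m}), at most $CN^{1-\eta}$ of these points have
$\Co_\nu(z;\Psi)>N^{-\eta}$.

It remains to count the points with $k_0(z)<m/2$. This set does not
depend on $\Psi$. By Proposition \ref{presp} and Markov's inequality,
the expected total area of the non-regular squares of any given side is
at most $CN/\Gamma$. If $k_0(z)<m/2$, then more than a quarter of the
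$mM$ squares that contain $z$ and have sides $\lambda_0B^{-i}$,
$0\le i<mM$, are not regular. The expected number of such points is
therefore at most $4CN/\Gamma\le C'N\eta^{1/4}$.
\end{proof}

\begin{rem}[Spin and statistics]
Neither Bose statistics nor the absence of spin has been used. Theorem
\ref{tdecay} holds with the same proof for particles with finitely many
spin components and a spin-independent Hamiltonian, and for fermions.
In the latter case $\nu=2$ describes the coherence of Cooper pairs.
\end{rem}

\section{Absence of condensation}\label{sbec}

We now translate Theorem \ref{tdecay} into a statement on the
one-particle density matrix.

\begin{thm}[Absence of condensation]\label{tbec}
Let $\Omega>0$ and let $V$ be admissible. For every $\delta>0$ there is
an $\eta>0$ such that, for all large $N$, the following holds with
probability at least $1-\delta$. For every low-lying state $\Psi$ of
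$H_N[V(\cdot/L)+U]$ there is a set $\G\subset\R^2$ with
\begin{equation}\label{bec}
\langle N_\G\rangle_\Psi\ge(1-\delta)N,\qquad
\|1_\G\gamma_\Psi1_\G\|\le N^{1-\eta}.
\end{equation}
In particular, $\Ex\,n_0(N,V+u_N)\to0$ as $N\to\infty$.
\end{thm}

\begin{proof}
Let $0<\eta\le\alpha$, and consider the points $z\in\Z^2$ with
$|z|\le(R_0+1)L$. Let $\beta N$ be the number of those with
$\Co_1(z;\Psi)>N^{-\eta}$. Let $\G$ be the union of the unit squares
$p_z=z+[0,1)^2$ over the remaining ones. By (\ref{tight}) and the
Cauchy-Schwarz inequality,
\begin{equation}\label{outside}
N-\langle N_\G\rangle\le CN\big(\beta^{1/2}+N^{-1/4}\big).
\end{equation}

Let $f$ be normalized and supported in $\G$, and let $f_z=1_{p_z}f$.
With $a(\cdot)$ the annihilation operator and $n=N^{\eta/2}$, put
$a_z=a(f_z)1_{\{N_{p_z}\le n\}}$. Then $\|a_z\|\le\sqrt n\|f_z\|$, and
by (\ref{tight})
\[
\Big\|a(f)\Psi-\sum_za_z\Psi\Big\|
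\le n^{-1/2}\sum_z\|f_z\|\langle N_{p_z}^2\rangle^{1/2}
\le C(N/n)^{1/2}.
\]
If $|z-z'|>4L^{1-\alpha}$, the operator $a_z^*a_{z'}$ moves one
particle from $Y_z$ to $X_z$. Consequently
\[
\Big\|\sum_za_z\Psi\Big\|^2\le n\sum_{z,z'}\|f_z\|\|f_{z'}\|
\big(N^{-\eta}+1_{\{|z-z'|\le4L^{1-\alpha}\}}\big)\le CnN^{1-\eta}.
\]
Since $\langle f|\gamma_\Psi f\rangle=\|a(f)\Psi\|^2$, this shows that
$\|1_\G\gamma_\Psi1_\G\|\le CN^{1-\eta/2}$. Splitting a general $f$
into its parts inside and outside $\G$, we also get
\begin{equation}\label{frac}
\|\gamma_\Psi\|/N\le C\big(N^{-\eta/2}+\beta^{1/2}\big).
\end{equation}
The constants so far do not depend on $\Lambda$ or $\eta$.

The critical points of $V$ in the disc $|y|\le R_0+1$ form a compact
null set. Given $\delta'>0$, cover it by finitely many open squares of
total area at most $\delta'$, and let $\Lambda$ be the rest of the
disc. By Theorem \ref{tdecay} there is an $\eta$ with
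$\Ex\sup_\Psi\beta\le3\delta'$ for all large $N$. If $\delta'$ is small
enough, Markov's inequality and (\ref{outside}) give (\ref{bec}), with
$\eta/3$ in place of $\eta$. The last assertion follows from
(\ref{frac}), since $\delta'$ is arbitrary.
\end{proof}

The perturbation $u_N$ can be absorbed into a trap that does not depend
on $N$. Let $C_0^2$ be the Banach space of $C^2$ functions on $\R^2$
that vanish at infinity together with their first and second
derivatives. Let $\mathsf P$ be any centered Gaussian measure on
$C_0^2$ whose Cameron-Martin norm satisfies
\begin{equation}\label{cm}
\|f\|_{\rm CM}\le C\|(1+|y|^2)f\|_{H^{10}}\qquad
\text{for }f\in C_c^\infty(\R^2).
\end{equation}
An example is the stationary Gaussian field with covariance
$(1-\Delta)^{-10}$, multiplied by $(1+|y|^2)^{-1}$ and by an
arbitrarily small positive constant.

\begin{cor}[Generic traps]
Let $\Omega>0$, and let $V\in C^2(\R^2)$ tend to infinity. Then
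\begin{equation}\label{gauss}
\lim_{N\to\infty}\int n_0(N,V+f)\,\mathsf P(df)=0 .
\end{equation}
The set of $f\in C_0^2$ for which there is Bose-Einstein condensation
in the trap $V+f$ has $\mathsf P$-measure zero and is meager.
\end{cor}

\begin{proof}
For fixed $N$ the function $f\mapsto n_0(N,V+f)$ is upper
semicontinuous. Indeed, if $f_k\to f$ uniformly, then ground states for
$V+f_k$ converge along a subsequence to a ground state for $V+f$,
because the resolvent is compact.

For each $y$ the Gaussian variable $\partial_1f(y)$ is non-degenerate
by (\ref{cm}). By Fubini's theorem, $V+f$ is therefore admissible
almost surely. Theorem \ref{tbec} and dominated convergence give
$\int\Ex\,n_0(N,V+f+u_N)\,\mathsf P(df)\to0$. The function $u_N$ is
supported in $|y|\le2L^\alpha$, so (\ref{small}) and (\ref{cm}) give
$\|u_N\|_{\rm CM}\le CL^{23\alpha-1/10}\ln L\to0$. By the
Cameron-Martin formula, the total variation distance between
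$\mathsf P$ and its translate by $u_N$ tends to zero, uniformly in the
$\xi_Q$. This proves (\ref{gauss}).

By Fatou's lemma, $\liminf_Nn_0(N,V+f)=0$ almost surely. The set of
such $f$ is a $G_\delta$, by upper semicontinuity. It is dense, since
$\mathsf P$ has full support by (\ref{cm}). Its complement is therefore
meager.
\end{proof}

\section{The harmonic trap}\label{sharm}

For $V(y)=|y|^2$ the trap in the laboratory frame is
$\Omega_c^2|x|^2/4$ with $\Omega_c^2=\Omega^2+4/N$. The limit
(\ref{limit}) is then the rapid rotation limit $\Omega_c-\Omega\to0$ at
a fixed number of particles per vortex, which is the situation
discussed in \cite{SHM02,B04}. Here the convergence in (\ref{main}) can
be made quantitative.

\begin{thm}[Condensate fraction, harmonic potential]
Let $\Omega>0$ and $V(y)=|y|^2$. For all large $N$,
\begin{equation}
\Ex\,n_0(N,V+u_N)\le C(\ln N)^{-1/10}.
\end{equation}
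\end{thm}

\begin{proof}
Take for $\Lambda$ the whole disc $|y|\le R_0+1$. The condition
$\nabla V\ne0$ was used only in Proposition \ref{presp}, to bound the
density of the image of Lebesgue measure under $V+u_N$. For
$r=|y|\ge L^{-\alpha}$ we have $\partial_r(V+u_N)\ge r$ by
(\ref{small}). In polar coordinates this shows that the image of this
region has density at most $2\pi$.

Proposition \ref{presp} thus remains true if we omit the squares for
which $2Q$ meets the disc $|x|\le L^{1-\alpha}$. For each side length
their total area is at most $CN^{1-\alpha}$, and we count them as not
regular. For $\eta\le\alpha$ this additional area is absorbed in the
right side of (\ref{decay}), which therefore holds for our $\Lambda$.
By (\ref{frac}) and Jensen's inequality,
\[
\Ex\,n_0(N,V+u_N)\le C\big(\eta^{1/8}+N^{-\eta/2}\big).
\]
The choice $\eta=(\ln N)^{-4/5}$ completes the proof.
\end{proof}

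\end{document}
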